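# Seriation of arbitrary Robinson graphons at the minimax rate in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random graph on $N$ vertices whose edges are independent and have probabilities at most $\rho$. Suppose that, under a hidden ordering of the vertices, the matrix $P$ of these probabilities is *Robinson*: its entries do not increase away from the diagonal. We give a randomized polynomial-time algorithm that returns an ordering and a matrix $\hat R$, Robinson in that ordering, such that $\sum_{i,j}|\hat R_{ij}-P_{ij}|\le N^{3/2}\rho^{1/2}\log^C N$ with high probability. We assume no smoothness, strict monotonicity, translation invariance, connectivity or spectral gap, and $\rho$ need not be known. The rate is minimax optimal up to the logarithmic factor. As a consequence, the polynomial-time Frobenius rate $N^{3/4}$, known for translation-invariant models, holds up to logarithms for all Robinson matrices.

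## 1. Introduction

Seriation asks us to place objects on a line so that similar objects end up close together. The standard formalization goes back to Robinson [18]. Given an ordering $\sigma$ of $V=\{1,\dots,N\}$, let $\mathcal R(\sigma)$ be the set of symmetric matrices $R\in[0,1]^{V\times V}$ with
$$R_{ik}\le\min(R_{ij},R_{jk})\qquad\text{whenever }\sigma(i)\le\sigma(j)\le\sigma(k).\tag{1}$$
If such a matrix is observed exactly, a valid ordering can be found efficiently [3].

In the statistical problem we observe only a random graph whose matrix $P$ of edge probabilities satisfies (1) for an unknown ordering. The main example is $P_{ij}=\rho\,w(v_i,v_j)$. Here the $v_i\in[0,1]$ are hidden positions, $\rho$ controls sparsity, and $w:[0,1]^2\to[0,1]$ is a *Robinson graphon*, meaning a symmetric function that satisfies (1) for the usual order on $[0,1]$.

The known rate guarantees for efficient algorithms require considerably more than (1). We show that (1) alone is enough.

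**Remark (Ambiguity and loss).** A general Robinson matrix can have exponentially many valid orderings, and still more that are almost valid. Distance to one "true" ordering is therefore not a usable loss. As in [4], we measure instead how far the reordered signal is from being Robinson. We use the entrywise $\ell_1$ norm:
$$\ell(\sigma)=\min_{R\in\mathcal R(\sigma)}\sum_{i,j}|P_{ij}-R_{ij}|.$$
Under a local slope condition, $\ell$ also controls the distance to the true ordering (Section 7).

Here is a simple form of our results.

**Theorem 1.** *There are an absolute constant $C$ and a randomized polynomial-time algorithm with the following property. For every Robinson graphon $w$, every $N\ge3$, every choice of positions and every $\rho\in[1/N,1]$, the algorithm, given only the graph, returns $\hat\sigma$ and $\hat R\in\mathcal R(\hat\sigma)$ such that*
$$\frac1{N^2}\sum_{i,j}\big|\rho^{-1}\hat R_{ij}-w(v_i,v_j)\big|\le\frac{\log^CN}{\sqrt{N\rho}}$$
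*with probability at least $1-N^{-2}$. No estimator has worst-case error $o(1/\sqrt{N\rho})$.*

### 1.1 Previous Work and Main Contributions

#### 1.1.1 Previous Work: Similar Algorithms and Proofs, Different Questions

Several of our tools come from elsewhere. Averaging over vertices with similar rows is the neighbourhood smoothing of Zhang, Levina and Zhu [20], although we choose the weights by a convex program. McConnell [16] encoded statements of the form "$j$ is not between $i$ and $a$" as parity equations, in the noiseless consecutive-ones problem. Rounding a tournament by random pivots is due to Ailon, Charikar and Newman [1]. The sorting argument in Section 6 comes from monotonicity testing [12].

#### 1.1.2 Previous Work: Similar Questions

Our starting point is the paper of Natik and Smith [17]. They analyze spectral seriation for Lipschitz graphons with non-vanishing derivative, under further conditions on the degree function and the spectrum. They ask whether their assumptions and rates are optimal.

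Giraud, Issartel and Verzelen [11] found the minimax rate for the largest position error over bi-Lipschitz matrices. The same authors [13] attained it in polynomial time under averaged upper and lower Lipschitz bounds. Faster rates are possible for graphons with sharp boundaries [14, 15]. Cai and Ma [5] study exact recovery for Toeplitz matrices, and Flammarion, Mao and Rigollet [10] study a related model with unimodal columns.

The closest work is that of Berenfeld, Carpentier and Verzelen [4], who use the Frobenius version of $\ell$. They point out the lack of polynomial-time guarantees for general Robinson matrices, and they treat two translation-invariant subclasses. For these they obtain the rate $N^{3/4}$ in polynomial time, while the minimax rate is $N^{1/2}$. Low-degree lower bounds [4, 9] indicate that this gap cannot be closed.

#### 1.1.3 Summary

1. We cover the whole Robinson class, including sparse graphs.
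2. We show that in $\ell_1$ there is no gap, beyond logarithms, between efficient and unrestricted estimators. Our dense rate $N^{3/2}$ implies the Frobenius rate $N^{3/4}$, whereas that Frobenius rate gives only $N^{7/4}$ in $\ell_1$.
3. The main new ingredient is Lemma 3. Any averaging of columns that is accurate in an operator-norm sense nearly preserves betweenness for *every* triple of rows, even if it mixes columns that are far apart in the hidden order.

### 1.2 Paper Guide

Section 2 gives the algorithm and the main theorems. Section 3 contains the deterministic facts about smoothing, and Section 4 applies them to the data. Section 5 analyzes the pairwise comparisons, and Section 6 turns them into an ordering. Applications and open questions are in Sections 7 and 8. The lower bound is proved in the Appendix.

## 2. Notation and Main Results

### 2.1 Notation for Random Graphs

Throughout, $1/N\le\rho\le1$, and $P\in[0,\rho]^{V\times V}$ satisfies (1) for some ordering. We observe a symmetric matrix $A$ with zero diagonal. Its entries above the diagonal are independent, lie in $[0,1]$, and have means $P_{ij}$. Set
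$$\varepsilon=\sqrt{N\rho}\ge1.$$
We write $x\lesssim y$ if $x\le y\log^CN$ for an absolute constant $C$. We may assume that $N$ exceeds any given absolute constant.

The $i$th row of a matrix $M$ is $M_i$, and $|M|$ is its entrywise absolute value. We write $\|\cdot\|_1$ for the entrywise $\ell_1$ norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|$ for the Euclidean or operator norm. The cut norm is
$$\|M\|_\square=\max\{x^\top My:\|x\|_\infty,\|y\|_\infty\le1\}.$$

In the proofs we label the vertices so that the hidden ordering is the identity. Two consequences of (1) are used repeatedly.

- Each column of $P$ is unimodal, so it has total variation at most $2\rho$. Hence
$$\sum_{i<N}\|P_{i+1}-P_i\|_1\le2N\rho.\tag2$$
- For $i<j$, the vector $P_i-P_j$ changes sign at most once. Indeed, it is nonnegative on $[1,i]$, nonincreasing on $[i,j]$, and nonpositive on $[j,N]$.

Finally, let $H=\lceil\log_2N\rceil$ and $\mathcal H=\{2^{-1},\dots,2^{-H}\}$. Every $u\in[0,1]$ satisfies
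$$u\le\frac1N+\sum_{h\in\mathcal H}h\,\mathbf 1\{u>h\}.\tag3$$

### 2.2 Review of Relevant Facts

**Matrix Bernstein inequality** [19, Theorem 1.6]. Let $Z_k$ be independent centered $N\times N$ random matrices with $\|Z_k\|\le b$. Suppose $\|\sum\mathbb EZ_kZ_k^\top\|\le v$ and $\|\sum\mathbb EZ_k^\top Z_k\|\le v$. Then
$$\mathbb P\Big(\big\|\textstyle\sum Z_k\big\|\ge t\Big)\le2N\exp\big(-t^2/(2v+2bt/3)\big).$$
In particular, $\|\sum Z_k\|^2\lesssim v+b^2$ with probability at least $1-N^{-5}$.

**Approximating the cut norm** [2]. By Grothendieck's inequality, a semidefinite program computes a number in $[\|M\|_\square,2\|M\|_\square]$ in polynomial time.

We also need a standard dyadic decomposition.

**Lemma 1.** *Let the columns of $M$ be indexed by $V$, and choose an interval $I_k\subset V$ for each row $k$. Then $\sum_k|\sum_{b\in I_k}M_{kb}|\le2(H+1)\|M\|_\square$.*

*Proof.* An interval is a disjoint union of dyadic intervals, with at most two of each length. So it suffices to prove the bound $\|M\|_\square$ when all nonempty $I_k$ are dyadic of the same length.

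Give the dyadic intervals $I$ of that length independent uniform signs $\zeta_I$. Put $y_b=\zeta_I$ for $b\in I$, and $x_k=\zeta_{I_k}\operatorname{sign}(\sum_{b\in I_k}M_{kb})$, with $x_k=0$ if $I_k$ is empty. The sum in question equals $\mathbb E\,x^\top My$. ∎

### 2.3 Kernels and the Algorithm

Let $g=\lceil15\log N\rceil$ and $\kappa=2g$. A *kernel* is a nonnegative $V\times V$ matrix $W$ with row sums $1$ and column sums at most $\kappa$. Thus $\|W\|\le\sqrt\kappa$. The kernel is *supported on $S$* if its columns outside $S$ vanish. Define
$$m_i(W)=\max_jW_{ij},\qquad K(W)=\sum_im_i(W),$$
$$|f|_W=\Big(\sum_{i,j}W_{ij}(f_i-f_j)^2\Big)^{1/2},\qquad\Gamma(W,M)=\max_{\|x\|\le1}|Mx|_W.$$
If $W$ averages over the cells of a partition, then $K(W)$ is the number of cells, and $\Gamma(W,M)$ measures how much the rows of $M$ vary within cells. The seminorm $|f|_W$ is at most $2\sqrt\kappa\|f\|$, so
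$$|\Gamma(W,M)-\Gamma(W,M')|\le2\sqrt\kappa\,\|M-M'\|.\tag4$$

For a probability vector $\omega$ on $V$, write $\bar M=\sum_x\omega_xM_x$. The *spread* of $M$ on a set $Y$ of columns is
$$\operatorname{sp}(M;\omega,Y)=\big\|\big(\omega_x(M_{xb}-\bar M_b)\big)_{x\in V,\,b\in Y}\big\|_\square.$$

A *tournament* is a family of signs $s_{ij}=-s_{ji}$ for $i\ne j$. We read $s_{ij}=1$ as "$i$ precedes $j$". The equation $s_{ji}=s_{ja}$ then says that $j$ is not between $i$ and $a$.

Let $\Lambda=\log^{C_0}N$, where the absolute constant $C_0$ is fixed in Proposition 9.

> **Algorithm 1 (Seriation).** Input: $A$.
>
> 1. Assign each vertex independently and uniformly to one of $S_1,S_2,S_3$. Let $J$ be the diagonal projection onto the coordinates in $S_3$.
> 2. Using only the partition and $AJ$, find a kernel $W$ that minimizes $K(W)^2+\Gamma(W,AJ)^2$, up to a factor $2$, among kernels supported on $S_1$. Find $W'$ in the same way for $S_2$. Put $B=AW'^\top$ and $\hat P=WB$.
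> 3. For $a\in V$ and $Y\subset V$, define the error bar
> $$r_a(Y)=\widehat{\operatorname{sp}}(B;W_a,Y)+m_a(W)|Y|,$$
> where $\widehat{\operatorname{sp}}\in[\operatorname{sp},2\operatorname{sp}]$ is computed only when needed.
> 4. Given a threshold $\theta$, build a system of equations as follows. For each ordered pair $i\neq j$ and each $h\in\mathcal H$, start from $Y=\{a\ne i,j:\hat P_{ia}-\hat P_{ja}>h\}$. While some $a\in Y$ satisfies
> $$\sum_{b\in Y}\big(\min(\hat P_{ib},\hat P_{ab})-\hat P_{jb}\big)_+>\Lambda\big(\theta+r_i(V)+r_j(V)+r_a(Y)\big),\tag5$$
> record the equation $s_{ji}=s_{ja}$ and delete $a$ from $Y$. Take the first $\theta\in\{1,2,4,\dots\}$ for which some tournament solves the system, and let $s$ be any solution.
> 5. Run Algorithm 2 on $(V,s)$ independently $3H$ times. For each resulting ordering $\sigma$, minimize $\|\hat P-R\|_1$ over $R\in\mathcal R(\sigma)$. Return the best pair $(\hat\sigma,\hat R)$.

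If no kernel exists in step 2, the algorithm returns an arbitrary ordering and $\hat R=0$.

> **Algorithm 2 (Balanced quicksort).** Input: a set $U$ and a tournament $s$.
>
> If $U$ is empty, return the empty ordering. For $p\in U$, let $U^-=\{v\in U:s_{vp}=1\}$ and $U^+=\{v\in U:s_{pv}=1\}$. Choose the pivot $p$ uniformly among those for which $|U^-|,|U^+|\le\frac78|U|$. Return the recursive ordering of $U^-$, then $p$, then the recursive ordering of $U^+$.

The running time is polynomial. Step 2 is a semidefinite program, because $\Gamma(W,AJ)^2$ is the top eigenvalue of a matrix that is linear in $W$. Step 4 uses polynomially many error bars, its system is linear over $\mathbb F_2$, and the system is empty once $\theta\ge N$. The fits in step 5 are linear programs.

Informally, the difficulty is that $\hat P$ is accurate only on average, while a single false equation could make the system unsolvable. We cannot certify that $\hat P_a$ is close to $P_a$. What we can certify is that $\hat P_a$ is close to the column-smoothed row of *some* vertex $\phi(a)$. The ordering induced by $\phi$, which need not be the hidden one, then solves the whole system.

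### 2.4 Statement of Main Results

**Theorem 2.** *There is an absolute constant $C$ such that, for $N\ge3$ and with probability at least $1-N^{-2}$, the output of Algorithm 1 satisfies*
$$\ell(\hat\sigma)\le\|\hat R-P\|_1\le N^{3/2}\rho^{1/2}\log^CN.$$

**Theorem 3.** *There are absolute constants $c>0$ and $N_0$ such that the following holds for $N\ge N_0$ and $\rho\in[1/N,1]$. For every estimator $\hat\sigma$, there is a two-block Robinson matrix $P\in[0,\rho]^{V\times V}$ for which, with Bernoulli edges, $\ell(\hat\sigma)\ge cN^{3/2}\rho^{1/2}$ with probability at least $1/2$. The same statement holds for $\|\hat M-P\|_1$ and every matrix estimator $\hat M$.*

Together these imply Theorem 1.

## 3. Properties of smoothed Robinson matrices

This section is deterministic. Fix any kernel $W$, and put
$$\gamma=1+\Gamma(W,P),\qquad F=PW^\top,\qquad(D_W)_{ib}=\sum_xW_{ix}|P_{ib}-P_{xb}|.$$

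**Lemma 2.** $\|D_W\|\lesssim\gamma$.

*Proof.* Let $p,q$ be nonnegative unit vectors. Define a matrix with rows indexed by pairs:
$$M_{(i,x),b}=p_iW_{ix}(P_{ib}-P_{xb})q_b.$$
Each row of $M$ changes sign at most once, so Lemma 1 gives $p^\top D_Wq=\|M\|_1\lesssim\|M\|_\square$.

Let $\|y\|_\infty\le1$ and $f=P(q_by_b)_b$. By Cauchy–Schwarz,
$$\|My\|_1=\sum_{i,x}p_iW_{ix}|f_i-f_x|\le|f|_W\le\gamma.$$
Hence $\|M\|_\square\le\gamma$. ∎

Each column of $F$ is a mixture of unimodal functions, and so may have valleys. The next lemma bounds their total depth at every vertex.

**Lemma 3.** *Let $y\in V$, and let $X\subset[1,y]$ and $Z\subset[y,N]$ be nonempty sets of at most $q$ vertices each. Then*
$$\sum_b\Big(\min\big(\max_{x\in X}F_{xb},\,\max_{z\in Z}F_{zb}\big)-F_{yb}\Big)_+\lesssim q\gamma.$$

*Proof.* Put
$$u_a=\max_{x\in X}(P_{xa}-P_{ya})_+,\qquad u'_a=\max_{z\in Z}(P_{za}-P_{ya})_+.$$
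By (1), $u$ is supported on $\{a<y\}$ and $u'$ on $\{a>y\}$. The sum in the lemma is at most $\sum_b\min((Wu)_b,(Wu')_b)$.

Expand $u$ and $u'$ by (3). On nonnegative numbers the minimum is subadditive in each argument, so the sum is at most $1$ plus $H^2$ terms of the form
$$\Delta=\sum_b\mu_b,\qquad\mu_b=\min\big(h(W\mathbf 1_U)_b,\;h'(W\mathbf 1_{U'})_b\big).$$
Here $h,h'\in\mathcal H$, $U=\{u>h\}$ and $U'=\{u'>h'\}$. We show that $\Delta\le2q\sqrt\kappa\,\gamma$.

*A test vector.* Choose $\alpha_b\in[0,h]$ and $\alpha_b'\in[0,h']$ with
$$\alpha_b(W\mathbf 1_U)_b=\alpha'_b(W\mathbf 1_{U'})_b=\mu_b.$$
Set
$$G_{ba}=\alpha_b\mathbf 1_U(a)-\alpha'_b\mathbf 1_{U'}(a),\qquad\xi_a=\sum_bW_{ba}G_{ba}.$$
The vector $\xi$ is nonnegative with sum $\Delta$ on $U$, nonpositive with sum $-\Delta$ on $U'$, and zero elsewhere. Also,
$$\sum_aW_{ba}G_{ba}=0\ \text{ for each }b,\qquad\sum_{a,b}W_{ba}G_{ba}^2=\sum_b(\alpha_b+\alpha_b')\mu_b\le(h+h')\Delta.$$
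By Cauchy–Schwarz and the bound on column sums, $\|\xi\|^2\le\kappa(h+h')\Delta$.

*Upper bound on $\xi^\top P\xi$.* The two relations above give
$$\xi^\top P\xi=\sum_{a,b}W_{ba}G_{ba}\big((P\xi)_a-(P\xi)_b\big)\le\sqrt{(h+h')\Delta}\;|P\xi|_W\le\sqrt\kappa\,\gamma\,(h+h')\Delta.\tag6$$

*Lower bound on $\xi^\top P\xi$.* Write $P_{ab}=\min(P_{ay},P_{by})+Q_{ab}$. The first term equals
$$\int_0^1\mathbf 1\{P_{ay}>t\}\,\mathbf 1\{P_{by}>t\}\,dt,$$
so it is a positive semidefinite matrix. By (1), $Q_{ab}\ge0$ when $a,b$ are on the same side of $y$, and $Q_{ab}\le0$ when they are on opposite sides. Thus $\xi_a\xi_bQ_{ab}\ge0$ for all $a,b$.

For each $a\in U$, pick $x\in X$ with $P_{xa}>P_{ya}+h$. Classify $a$ by this $x$ and by whether $a\le x$. This gives at most $2q$ classes. Let $a\le b$ lie in the same class.

- If $b\le x$, then $P_{ab}\ge P_{ax}>P_{ay}+h$.
- If $a>x$, then $P_{ab}\ge P_{xb}>P_{by}+h$.

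So $Q_{ab}\ge h$ within each class. By Cauchy–Schwarz over the classes,
$$\sum_{a,b\in U}\xi_a\xi_bQ_{ab}\ge\frac{h\Delta^2}{2q}.$$
The same argument applies to $U'$. Hence $\xi^\top P\xi\ge(h+h')\Delta^2/(2q)$, and comparison with (6) finishes the proof. ∎

For a finite sequence, let
$$\operatorname{val}(f_0,\dots,f_q)=\max_{k\le l\le m}\big(\min(f_k,f_m)-f_l\big)\ge0$$
be the depth of its deepest valley.

**Lemma 4.** *If $x_0\le\dots\le x_q$ and $q\le6N$, then $\sum_b\operatorname{val}(F_{x_0b},\dots,F_{x_qb})\lesssim q\gamma$.*

*Proof.* The sum vanishes for $q\le1$. Otherwise let $c=\lfloor q/2\rfloor$. If $k\le l\le c<m$, then
$$\min(f_k,f_m)-f_l\le(\min(f_k,f_c)-f_l)_++(\min(f_k,f_m)-f_c)_+.$$
A symmetric bound holds if $k<c\le l\le m$. Therefore
$$\operatorname{val}(f_0,\dots,f_q)\le\operatorname{val}(f_0,\dots,f_c)+\operatorname{val}(f_c,\dots,f_q)+\big(\min(\max_{k<c}f_k,\max_{m>c}f_m)-f_c\big)_+.$$
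Sum over the columns, bound the last term by Lemma 3, and recurse. There are $O(\log N)$ levels, each contributing $\lesssim q\gamma$. ∎

Now fix a probability vector $\omega$, and put $d_b=\sum_x\omega_x|F_{xb}-\bar F_b|$. Let $x(t)$, $t\in[0,1]$, be the quantile function of $\omega$. It is nondecreasing, and $x(t)$ has law $\omega$ when $t$ is uniform.

**Lemma 5.** *For every $Y\subset V$,*
$$\operatorname{sp}(F;\omega,Y)\le\sum_{b\in Y}d_b\lesssim\operatorname{sp}(F;\omega,Y)+\gamma.$$

*Proof.* The first inequality is immediate. For the second, put $f_b(t)=F_{x(t)b}-\bar F_b$ and $L_b=\sup_I\int_If_b$, where $I$ ranges over subintervals of $[0,1]$. The supremum is attained at a possibly empty union of consecutive level sets of $x(\cdot)$. Lemma 1, applied to the transposed matrix, therefore gives
$$\sum_{b\in Y}L_b\lesssim\operatorname{sp}(F;\omega,Y).$$

For $p\in\mathcal H$, let $\lambda_b(p)$ be the largest $\lambda$ for which $\{f_b\ge\lambda\}$ has measure at least $p$. Applying (3) to the measure of each superlevel set gives
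$$d_b=2\int(f_b)_+\le\frac2N+2\sum_{p\in\mathcal H}p\,\lambda_b(p)_+.\tag7$$

Fix $p$ and $b$. Choose an interval $I$ of length $p/3$ such that $\{f_b\ge\lambda_b(p)\}$ has measure at least $p/3$ on each side of $I$. Draw three independent batches of $1/p$ uniform points. Let $v_b$ be the value of $\operatorname{val}$ for $f_b$ along the sorted union of the batches.

With probability at least $(1-e^{-1/3})^3>1/50$, the first batch hits the superlevel set to the left of $I$, the second hits $I$, and the third hits the superlevel set to the right of $I$. Given this event, the first point $t$ of the second batch to fall in $I$ is uniform on $I$, and $v_b\ge\lambda_b(p)-f_b(t)$. Thus
$$p\,\lambda_b(p)_+\le3L_b+50p\,\mathbb Ev_b.$$
The same points can be used for all $b$, and Lemma 4 gives $p\sum_bv_b\lesssim\gamma$. Summing (7) over $b\in Y$ completes the proof. ∎

**Proposition 6.** *There is a vertex $\phi$ such that*
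$$\|\bar F-F_\phi\|_1\lesssim\operatorname{sp}(F;\omega,V)+\gamma$$
*and, simultaneously for all $Y\subset V$,*
$$\sum_{b\in Y}(\bar F_b-F_{\phi b})_+\lesssim\operatorname{sp}(F;\omega,Y)+\gamma.$$

*Proof.* By averaging, for any $Y$, each third of $[0,1]$ contains a point $t$ with
$$\sum_{b\in Y}|F_{x(t)b}-\bar F_b|\le3\sum_{b\in Y}d_b.$$
Let $\phi=x(t)$ for such a point in the middle third, with $Y=V$. Lemma 5 gives the first claim.

Given any $Y$, choose vertices $x\le\phi\le z$ in the same way from the outer thirds. Then
$$(\bar F_b-F_{\phi b})_+\le|\bar F_b-F_{xb}|+|\bar F_b-F_{zb}|+(\min(F_{xb},F_{zb})-F_{\phi b})_+.$$
Sum over $b\in Y$, and apply Lemma 5 and Lemma 3 with $q=1$. ∎

## 4. Convergence of the smoothed adjacency matrix

### 4.1 Existence of accurate kernels

Call $S\subset V$ *dense* if it meets every set of $g$ consecutive vertices. In that case choose $\tau:V\to S$ with $|\tau(i)-i|<g$, and let $T_S$ be the kernel with a $1$ in each position $(i,\tau(i))$. Each step $(k,k+1)$ lies between $i$ and $\tau(i)$ for at most $\kappa$ values of $i$. So (2) gives
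$$\|P-T_SP\|_F^2\le\rho\,\|P-T_SP\|_1\le2\kappa\varepsilon^2.\tag8$$

**Lemma 7.** *Every dense set $S$ supports a kernel $W^0$ with $K(W^0)+\Gamma(W^0,P)\lesssim\varepsilon$.*

*Proof.* The increasing function
$$\psi(i)=\rho i+\sum_{k<i}\|P_{k+1}-P_k\|_1$$
is at most $3\varepsilon^2$. Partition $S$ into cells according to the value of $\lfloor\psi/\varepsilon\rfloor$. There are at most $3\varepsilon+1$ cells. Each has at most $2\varepsilon/\rho$ vertices, whose rows are within $\ell_1$ distance $\varepsilon$ of each other.

Let $W^0_i$ be uniform on the cell containing $\tau(i)$. This defines a kernel with $K(W^0)\le\kappa(3\varepsilon+1)$.

Let $f=Px$ with $\|x\|\le1$, and let $o_Z(b)$ be the oscillation of column $b$ of $P$ on the cell $Z$. Then $\sum_Zo_Z(b)\le2\rho$. For $j,j'\in Z$, Cauchy–Schwarz gives $(f_j-f_{j'})^2\le\varepsilon\sum_bo_Z(b)x_b^2$. Therefore
$$\sum_Z\frac1{|Z|}\sum_{j,j'\in Z}(f_j-f_{j'})^2\le\frac{2\varepsilon}\rho\cdot\varepsilon\cdot2\rho=4\varepsilon^2.$$
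It follows that $|f|_{W^0}\le\|f-T_Sf\|+2\sqrt\kappa\,\varepsilon$, which is $\lesssim\varepsilon$ by (8). ∎

### 4.2 The estimate and its error bars

From now on, $W,W',B,\hat P$ are the objects in Algorithm 1. We write $F=PW'^\top$, $m_a=m_a(W)$ and $E=|\hat P-P|$.

**Proposition 8.** *With probability at least $1-N^{-3}$, the following hold.*

1. $\|E\|\lesssim\varepsilon$.
2. $\sum_{a\in Y}r_a(Y)\lesssim\varepsilon|Y|$ *for all* $Y\subset V$.
3. *There is a map $\phi:V\to V$ such that, for all $a$ and $Y$,*
$$\|\hat P_a-F_{\phi(a)}\|_1\lesssim\varepsilon+r_a(V),\qquad\sum_{b\in Y}(\hat P_{ab}-F_{\phi(a)b})_+\lesssim\varepsilon+r_a(Y).$$

*Proof. The kernels.* All three parts are dense, except with probability at most $3N(2/3)^g\le3N^{-5}$. Matrix Bernstein gives $\|A-P\|\lesssim\varepsilon$, except with probability $N^{-5}$.

On these events, Lemma 7 and (4) show that both optimal values in step 2 are $\lesssim\varepsilon^2$. Using (4) again, $K(W)+\Gamma(W,PJ)\lesssim\varepsilon$. Since $PT_{S_3}^\top=PJT_{S_3}^\top$, we also have
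$$\Gamma(W,P)\le\sqrt\kappa\,\Gamma(W,PJ)+2\sqrt\kappa\,\|P-PT_{S_3}^\top\|.$$
The same holds for $W'$. By (8),
$$K(W),\ K(W'),\ \Gamma(W,P),\ \Gamma(W',P)\lesssim\varepsilon.\tag9$$

*The noise.* Condition on the partition and on $AJ$. This fixes $W$ and $W'$, and leaves the law of the entries between $S_1$ and $S_2$ unchanged. Let
$$\eta_a=\|\operatorname{diag}(W_a)^{1/2}(B-F)\|.$$
The matrix here is the sum of the independent centered terms
$$(A_{xc}-P_{xc})\sqrt{W_{ax}}\;e_x(W'e_c)^\top,\qquad x\in S_1,\ c\in S_2,$$
where the $e_x$ are the standard basis vectors. Each term has norm at most $\sqrt{\kappa m_a}$.

Since $\operatorname{Var}(A_{xc})\le\rho$, the two variance parameters are at most $\rho m_a\|W'\|_F^2\le\rho m_aK(W')$ and $\rho\|W'\|^2\le\rho\kappa$. By matrix Bernstein and (9), outside a further event of probability $N^{-4}$,
$$\eta_a^2\lesssim\rho+\varepsilon m_a,\qquad\text{and hence}\qquad\eta_a\sqrt{|Y|}\lesssim\varepsilon+m_a|Y|,\tag{10}$$
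for all $a$ and $Y$.

If $\|y\|_\infty\le1$ and $y$ is supported on $Y$, then $\sum_xW_{ax}|((B-F)y)_x|\le\eta_a\sqrt{|Y|}$. Therefore
$$\sum_{b\in Y}|\hat P_{ab}-(WF)_{ab}|\le\eta_a\sqrt{|Y|},\qquad\big|\operatorname{sp}(B;W_a,Y)-\operatorname{sp}(F;W_a,Y)\big|\le2\eta_a\sqrt{|Y|}.\tag{11}$$

*Part 1.* Entrywise,
$$E\le|\hat P-WF|+D_WW'^\top+D_{W'}^\top.$$
Row $a$ of the first term has Euclidean norm at most $\eta_a$. By (9) and (10), $\sum_a\eta_a^2\lesssim N\rho+\varepsilon K(W)\lesssim\varepsilon^2$. The other two terms have operator norm $\lesssim\varepsilon$ by Lemma 2.

*Part 2.* We have
$$\operatorname{sp}(F;W_a,Y)\le2\sum_{b\in Y}\sum_xW_{ax}|F_{xb}-F_{ab}|\le2\sum_{b\in Y}(D_WW'^\top)_{ab}.$$
The sum of this over $a\in Y$ is at most $2\|D_WW'^\top\|\,|Y|\lesssim\varepsilon|Y|$. Now use (10), (11) and $\sum_am_a\lesssim\varepsilon$.

*Part 3.* Apply Proposition 6 with the kernel $W'$ and $\omega=W_a$. Then $\bar F=(WF)_a$, and (9)–(11) give both bounds. ∎

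## 5. Error bound for the pairwise comparisons

We work on the event of Proposition 8. First we show that the system in step 4 is solvable at a small threshold. Then we show that each of its solutions is accurate.

**Proposition 9.** *If $C_0$ is a large enough absolute constant, the system is solvable for every $\theta\ge\varepsilon$. In particular, the algorithm selects $\theta\le2\varepsilon$.*

*Proof.* Order the vertices by their values of $\phi$, breaking ties arbitrarily, and let $s^*$ be the tournament of this order. Suppose that $s^*_{ji}\ne s^*_{ja}$. Then $\phi(j)$ lies weakly between $\phi(i)$ and $\phi(a)$.

For any $Y$, the left side of (5) is at most
$$\begin{aligned}&\sum_b\big(\min(F_{\phi(i)b},F_{\phi(a)b})-F_{\phi(j)b}\big)_+\\&\qquad+\|\hat P_i-F_{\phi(i)}\|_1+\|\hat P_j-F_{\phi(j)}\|_1+\sum_{b\in Y}(\hat P_{ab}-F_{\phi(a)b})_+.\end{aligned}$$
By Lemma 3, (9) and Proposition 8(3), this is $\lesssim\varepsilon+r_i(V)+r_j(V)+r_a(Y)$.

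None of the implicit constants so far depends on $C_0$. We choose $C_0$ so that $\Lambda$ is at least the implicit factor here. Then (5) fails for this triple, and the equation $s_{ji}=s_{ja}$ is not recorded. So $s^*$ satisfies every recorded equation. ∎

**Proposition 10.** *There are numbers $c_i\ge0$ with $\sum_ic_i\lesssim N\varepsilon$ such that the tournament $s$ from step 4 satisfies*
$$\sum_{a\ne i,j}(P_{ia}-P_{ja})_+\,\mathbf 1\{s_{ji}\ne s_{ja}\}\le c_i+c_j\qquad\text{for all }i\ne j.\tag{12}$$

*Proof.* Put $t_i=\varepsilon+\|E_i\|_1+r_i(V)$. By Proposition 8, $\sum_it_i\lesssim N\varepsilon$.

Fix $i,j,h$, and let $Y=Y_h$ be the set that remains when the loop in step 4 stops. At least $|Y|^2/4$ ordered pairs $(a,b)\in Y^2$ have $a$ weakly between $i$ and $b$ in the hidden order. For such a pair, $P_{ab}\ge P_{ib}$, and so
$$\min(\hat P_{ib},\hat P_{ab})-\hat P_{jb}\ge h-E_{ib}-E_{ab}.$$
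Inequality (5) fails for every $a\in Y$. Summing over $a\in Y$ gives
$$\frac{h|Y|^2}4-|Y|\,\|E_i\|_1-|Y|\,\|E\|\le\Lambda\Big(|Y|\big(2\varepsilon+r_i(V)+r_j(V)\big)+\sum_{a\in Y}r_a(Y)\Big).$$
Parts 1 and 2 of Proposition 8 now yield $h|Y_h|\lesssim t_i+t_j$.

A vertex $a$ with $\hat P_{ia}-\hat P_{ja}>h$ and $s_{ji}\ne s_{ja}$ was never deleted, so it belongs to $Y_h$. By (3), the left side of (12) is at most
$$\|E_i\|_1+\|E_j\|_1+1+\sum_{h\in\mathcal H}h|Y_h|\lesssim t_i+t_j.$$
Take $c_i$ to be $t_i$ times the implicit factor. ∎

## 6. Postprocessing: from comparisons to an ordering

The tournament $s$ need not be transitive. The next result shows that quicksort repairs this at polylogarithmic cost.

**Proposition 11.** *If $s$ satisfies (12), the output $\sigma$ of Algorithm 2 satisfies $\mathbb E\,\ell(\sigma)\lesssim\sum_ic_i$.*

*Proof. Step 1: the pivots.* Suppose that $k\ge1$ vertices of a set $U$ of size $m$ have $|U^+|>7m/8$. Their average out-degree is at most $(k-1)/2+m-k$, so $k<m/4$. The same holds for $U^-$. Hence at least half of the vertices are eligible, and each is chosen with probability at most $2/m$. The recursion has at most $D=O(\log N)$ levels.

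Say that two vertices are *compared* if one is the pivot of a set containing the other. Each level contributes at most $3\sum_ic_i$ in expectation to the following sum:
$$\mathbb E\sum_{\{i,j\}\text{ compared}}(c_i+c_j)\le3D\sum_ic_i.\tag{13}$$

*Step 2: one level set.* Fix a vertex $a$ and a level $0<t\le P_{aa}$. Call $i$ *central* if $P_{ia}\ge t$. Call a non-central vertex $j$ *left* if $s_{ja}=1$, and *right* otherwise. A central $i$ and a non-central $j$ form a *bad pair* if $s_{ji}\ne s_{ja}$. Let $X_{a,t}$ be the number of bad pairs that are compared.

We construct an interval $I_{a,t}$ of $\sigma$. Follow the set containing $a$ down the recursion until its pivot $p$ is central. Exclude all vertices separated from $a$ before that time, and include $p$. Then descend from the left child of $p$, using these rules until the current set is empty:

- If the pivot is central, include it and its right child, and continue in its left child.
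- If the pivot is left, exclude it and its left child, and continue in its right child.
- If the pivot is right, include the whole current set and *abort*.

Treat the right child of $p$ by the mirror-image rules. The included vertices form an interval of $\sigma$. This interval contains $a$, because $a$ follows every left pivot and precedes every right pivot.

Consider a vertex that is wrongly included or excluded, and is not in an aborted set.

- If it is central and excluded, it formed a bad pair with the pivot at which it was excluded.
- If it is a left vertex included from the left child of $p$, it formed a bad pair with the central pivot at which it was included.
- If it is a right vertex in the left child of $p$, it formed a bad pair with $p$.

The right child of $p$ is symmetric. Each such vertex is the non-pivot member of a compared bad pair, so there are at most $X_{a,t}$ of them.

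If a current set $U$ in the left descent contains $k$ right vertices, it is aborted with conditional probability at most $2k/|U|$. Its expected contribution to the error is therefore at most $2k$. Also $k\le X_{a,t}$, since each of these vertices formed a bad pair with $p$. Summing over both descents,
$$\mathbb E\,\big|I_{a,t}\,\triangle\,\{i:P_{ia}\ge t\}\big|\le(1+4D)\,\mathbb EX_{a,t}.\tag{14}$$

*Step 3: all level sets.* Put $M_{ia}=\int_0^{P_{aa}}\mathbf 1\{i\in I_{a,t}\}\,dt$. In the order $\sigma$, each column of $M$ is unimodal with its maximum on the diagonal.

The quantity $\sum_a\int X_{a,t}\,dt$ is exactly the sum of the left side of (12) over all ordered compared pairs. Combining (12)–(14),
$$\mathbb E\|M-P\|_1\le6D(1+4D)\sum_ic_i.$$

*Step 4: symmetry.* It remains to show that $\ell(\sigma)\le6\delta$, where $\delta=\|M-P\|_1$. Relabel the vertices by $\sigma$. Let a superscript $\circ$ denote replacing all entries strictly below the diagonal by $1$. Then $M^\circ$ has nondecreasing columns, $(M^\top)^\circ$ has nonincreasing rows, and both are within $\ell_1$ distance $\delta$ of $P^\circ$.

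Sort each column of $(M^\top)^\circ$ into nondecreasing order, and call the result $R$. Sorting preserves entrywise inequalities between columns, so the rows of $R$ are still nonincreasing. Sorting is also an $\ell_1$ contraction that fixes $M^\circ$, so $\|R-M^\circ\|_1\le2\delta$ and $\|R-P^\circ\|_1\le3\delta$. Reflecting the upper triangle of $R$ gives a member of $\mathcal R(\sigma)$ within $6\delta$ of $P$. ∎

*Proof of Theorem 2.* Condition on the outcome of steps 1–4, on the event of Proposition 8. By Propositions 10 and 11 and Markov's inequality, each run of Algorithm 2 gives $\ell(\sigma)\lesssim N\varepsilon$ with probability at least $1/2$. Some run does so, except with probability $2^{-3H}\le N^{-3}$. For that run,
$$\|\hat R-P\|_1\le\ell(\sigma)+2\|\hat P-P\|_1\le\ell(\sigma)+2N\|E\|\lesssim N\varepsilon.$$
The total failure probability is at most $2N^{-3}\le N^{-2}$. ∎

## 7. Applications

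### 7.1 Frobenius loss

**Corollary 12.** *On the event of Theorem 2,*
$$\min_{R\in\mathcal R(\hat\sigma)}\|P-R\|_F\lesssim(N\rho)^{3/4}.$$
*Suppose instead that the errors $A_{ij}-P_{ij}$, $i<j$, are independent, centered and $1$-sub-Gaussian. Then both this bound and $\ell(\hat\sigma)\lesssim N^{3/2}$ can be achieved in polynomial time, with $\rho=1$ and probability at least $1-2N^{-2}$.*

*Proof.* The entrywise minimum $R=\min(\hat R,\rho)$ lies in $\mathcal R(\hat\sigma)$, and $\|P-R\|_F^2\le\rho\|P-\hat R\|_1$.

For sub-Gaussian errors, let $T$ be a large constant times $\sqrt{\log N}$. Each error agrees, with probability at least $1-N^{-4}$, with a centered variable bounded by $T$. To construct it, set the error to zero outside $[-T,T]$, and then replace it by $T$ or $-T$ with the small probability that restores mean zero. Now run Algorithm 1 on the entries $(A_{ij}+T)/(2T+1)$, clipped to $[0,1]$. Undoing the rescaling costs a factor $2T+1$, and clipping the fitted matrix to $[0,1]$ preserves (1). ∎

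This extends the polynomial-time rate of [4] to every bounded Robinson matrix. It matches the low-degree lower bounds of [4, 9] up to logarithms.

### 7.2 Recovering the positions

**Corollary 13.** *Let $P_{ij}=\rho\,w(i/N,j/N)$ for a Robinson graphon $w$. Suppose there are $\alpha>0$ and $r\in(0,1/4]$ such that*
$$w(x,z)-w(y,z)\ge\alpha|x-y|$$
*whenever $x$ is between $y$ and $z$ and $r/20\le|x-z|\le|y-z|\le r$. Then, on the event of Theorem 2 and up to reversal of $\hat\sigma$,*
$$\sum_i|\hat\sigma(i)-i|\le C(\alpha,r)\,N^{3/2}\rho^{-1/2}\log^CN.$$

All the "nice" graphons of [17] satisfy this condition, which also allows $w$ to jump and to vanish away from the diagonal. For $\rho=N^{-\tau}$, the exponent is $2-\frac{1-\tau}2$, compared with $2-\frac{1-\tau}3$ in [17].

*Proof.* Constants in this proof depend on $\alpha$ and $r$. Let $b_i=\|\hat R_i-P_i\|_1$ and $L=\rho^{-1}\sum_ib_i$. Total displacement is at most twice the number of inversions [8], so it suffices to show that there are $O(L)$ inversions. We may assume that $N$ is large and $L/N^2$ is small.

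Put $q=\lfloor rN/10\rfloor$. Call a pair *dirty* if $|\hat R_{ij}-P_{ij}|\ge\alpha\rho q/(2N)$. There are $O(L)$ dirty pairs. Suppose $x<y<z$ have gaps at least $q$, span at most $10q$, and contain no dirty pair. Then $\hat R_{xz}<\min(\hat R_{xy},\hat R_{yz})$, so $\hat\sigma$ puts $y$ between $x$ and $z$.

Choose a uniform *landmark* in every second block of $q$ consecutive vertices. Let $\mathcal B$ be the set of vertices that form a dirty pair with a landmark. By Markov's inequality, some choice has no dirty pair of landmarks and $|\mathcal B|=O(L/N)\le q/2$. The observation above shows that $\hat\sigma$ is monotone on the landmarks, say increasing.

Let $u,v\notin\mathcal B$ with $v\ge u+8q$. Apply the same observation to $u$ and the first two landmarks in $[u+q,N]$, and to $v$ and the last two landmarks in $[1,v-q]$. This gives $\hat\sigma(u)<\hat\sigma(v)$.

So every inverted pair $j<i$ outside $\mathcal B$ has $i-j<8q$. If $j\le N/2$, consider the at least $q/2$ vertices $a\in(j+9q,j+10q]\setminus\mathcal B$. For these, $\hat\sigma(i)<\hat\sigma(j)<\hat\sigma(a)$, so $\hat R_{ia}\le\hat R_{ja}$. On the other hand, $P_{ia}-P_{ja}\ge\alpha\rho(i-j)/N$. Hence
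$$i-j=O\big(\max(b_i,b_j)/\rho\big).$$
If $j>N/2$, use $a\in[i-10q,i-9q)\setminus\mathcal B$ instead. There are therefore $O(L)$ inversions outside $\mathcal B$, and at most $N|\mathcal B|=O(L)$ others. ∎

## 8. Discussion

The Robinson property alone allows efficient seriation at the minimax $\ell_1$ rate, up to logarithms. Three questions remain.

First, our algorithm solves many semidefinite programs, and we have not optimized the power of the logarithm. It is not a practical replacement for spectral seriation. Lemma 3 applies to any kernel with small $\Gamma(W,P)$, so cheaper kernels may suffice.

Second, our guarantee is for an average error. It does not imply the maximum-error bounds of [11, 13, 14, 15, 17], which hold under additional assumptions. It would be useful to know the weakest assumption under which those bounds are attainable efficiently.

Third, we assume that $P$ is exactly Robinson. Arbitrary perturbations can be handled in the maximum norm [7], but Lemma 3 uses (1) exactly. We do not know how our algorithm behaves when the model is misspecified.

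## References

1. N. Ailon, M. Charikar and A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM* 55 (2008).
2. N. Alon and A. Naor. Approximating the cut-norm via Grothendieck's inequality. *SIAM J. Comput.* 35 (2006).
3. J. E. Atkins, E. G. Boman and B. Hendrickson. A spectral algorithm for seriation and the consecutive ones problem. *SIAM J. Comput.* 28 (1998).
4. C. Berenfeld, A. Carpentier and N. Verzelen. Seriation of Toeplitz and latent position matrices: optimal rates and computational trade-offs. arXiv:2408.10004.
5. T. T. Cai and R. Ma. Matrix reordering for noisy disordered matrices: optimality and computationally efficient algorithms. *IEEE Trans. Inform. Theory* 70 (2024).
6. X. Chen, A. Guntuboyina and Y. Zhang. On Bayes risk lower bounds. *J. Mach. Learn. Res.* 17 (2016).
7. V. Chepoi and M. Seston. Seriation in the presence of errors: a factor 16 approximation algorithm for $\ell_\infty$-fitting Robinson structures to distances. *Algorithmica* 59 (2011).
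8. P. Diaconis and R. L. Graham. Spearman's footrule as a measure of disarray. *J. Roy. Statist. Soc. B* 39 (1977).
9. B. Even, C. Giraud and N. Verzelen. Computational barriers for permutation-based problems, and cumulants of weakly dependent random variables. arXiv:2507.07946.
10. N. Flammarion, C. Mao and P. Rigollet. Optimal rates of statistical seriation. *Bernoulli* 25 (2019).
11. C. Giraud, Y. Issartel and N. Verzelen. Localization in 1D non-parametric latent space models from pairwise affinities. *Electron. J. Stat.* 17 (2023).
12. O. Goldreich, S. Goldwasser, E. Lehman, D. Ron and A. Samorodnitsky. Testing monotonicity. *Combinatorica* 20 (2000).
13. Y. Issartel, C. Giraud and N. Verzelen. Minimax optimal seriation in polynomial time. arXiv:2405.08747.
14. J. Janssen, N. Lin and A. Smith. Convergence rates of ordering, testing and estimation procedures for graphons with fast boundary decay rates. arXiv:2605.27172.
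15. J. Janssen and A. Smith. Reconstruction of line-embeddings of graphons. *Electron. J. Stat.* 16 (2022).
16. R. M. McConnell. A certifying algorithm for the consecutive-ones property. *Proc. SODA* (2004).
17. A. Natik and A. Smith. Consistency of spectral seriation. arXiv:2112.04408.
18. W. S. Robinson. A method for chronologically ordering archaeological deposits. *American Antiquity* 16 (1951).
19. J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
20. Y. Zhang, E. Levina and J. Zhu. Estimating network edge probabilities by neighbourhood smoothing. *Biometrika* 104 (2017).

## Appendix: Proof of Theorem 3

Let $z$ be uniform on $\{\pm1\}^N$. Put $\delta=c_1\sqrt{\rho/N}$ for a small constant $c_1\le1/2$, and
$$P^z_{ij}=\frac\rho2+\delta\,\mathbf 1\{z_i=z_j\}.$$
This matrix has entries at most $\rho$, and it is Robinson once the vertices are sorted by $z$.

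The Kullback–Leibler divergence of each edge from $\mathrm{Bernoulli}(\rho/2)$ is at most $4\delta^2/\rho$. So the mutual information satisfies $I(z;A)\le2c_1^2N$.

Call an answer *successful* if its loss is less than $\delta N^2/40$. We use Fano's inequality in the following form (see [6]). If every fixed answer is successful with probability at most $p$ over $z$, then every estimator is successful with probability at most
$$\frac{I(z;A)+\log2}{\log(1/p)}.$$
It therefore suffices to show that $p\le e^{-c_2N}$ for an absolute $c_2>0$ and large $N$, and then to take $c_1$ small.

*Orderings.* Fix $\sigma$, and take three consecutive blocks of $k=\lfloor N/3\rfloor$ vertices in that order. By Hoeffding's inequality, except with probability $6e^{-k/8}$, each block contains at least $k/4$ vertices of each sign.

In that case, for each $i$ in the first block, choose at least $k/4$ disjoint pairs $(j,l)$ with $j$ in the second block, $l$ in the third, and $z_j\ne z_i=z_l$. Every $R\in\mathcal R(\sigma)$ has $R_{il}\le R_{ij}$, whereas $P^z_{il}=P^z_{ij}+\delta$. So each pair contributes at least $\delta$ to the error in row $i$. Thus $\ell(\sigma)\ge\delta k^2/4\ge\delta N^2/40$ for large $N$.

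*Matrices.* If $z$ and $z'$ differ in $h$ coordinates, then $\|P^z-P^{z'}\|_1=2\delta h(N-h)$. If one matrix is successful for both, it follows that $\min(h,N-h)<N/4$. By Hoeffding's inequality, a fixed matrix is therefore successful with probability at most $2e^{-N/8}$.

Since $\delta N^2=c_1N^{3/2}\rho^{1/2}$, both claims follow. ∎
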